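\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\DeclareMathOperator{\gr}{gr}

\title{Artin groups and left-orderability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Artin groups of spherical type, of FC type and of large type are left-orderable. Using residue groups of left total preorders, we also show that an arbitrary Artin group is left-orderable if and only if its pure subgroup is.
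\end{abstract}

\section{Introduction}

\subsection{Backgrounds on orderability of Artin groups}

Let $S$ be a finite set with a label $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$ on each pair of distinct elements. The Artin group $A$ has generators $\sigma_s$ $(s\in S)$ and, for each finite label, the relation
\[\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots\]
with $m_{st}$ letters on each side. Adding the relations $\sigma_s^2=1$ gives the Coxeter group $W$, in which we write $s$ for the image of $\sigma_s$. The kernel $P$ of $A\to W$ is the pure Artin group. For $J\subseteq S$, the corresponding groups $A_J$, $W_J$ and $P_J$ are subgroups of $A$, $W$ and $P$ by \cite{vdL}. The group $A$ is of \emph{spherical type} if $W$ is finite. It is of \emph{FC type} if $W_J$ is finite whenever all labels in $J$ are finite. It is of \emph{large type} if no label equals $2$.

A left order on a group is a total order preserved by left multiplication. In this paper the trivial group counts as left-orderable. Dehornoy \cite{Deh} proved that braid groups are left-orderable, which raised the question of whether all Artin groups are. To our knowledge, the question has remained open even in spherical type, where Mulholland and Rolfsen \cite{MR} reduced it to the single group of type $E_8$.

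One approach is to embed $A$ in the mapping class group of a surface with boundary, which is left-orderable \cite{RW,SW}. By \cite{PV,Cri}, this works for the types $A_n$, $B_n$, $D_n$, $H_3$ and $I_2(m)$. However, Wajnryb \cite{Waj} showed that the natural representation by Dehn twists has a kernel in types $E_6$, $E_7$ and $E_8$. Arcis and Paris \cite{AP} developed a Garside-theoretic version of Dehornoy's construction and applied it to the types $A_n$ and $I_2(m)$.

A second approach is to prove a stronger property. Right-angled Artin groups are bi-orderable \cite{DT}. When all finite labels are even, Artin groups of FC type \cite{BMP} and of large type \cite{Bla} are poly-free. Both properties imply local indicability, which fails for most irreducible groups of spherical type \cite{MR}.

The closest earlier result concerns pure subgroups. Building on the linearity theorem of Cohen and Wales \cite{CW} and Digne \cite{Dig}, Marin \cite{Mar} proved that pure Artin groups of spherical type are residually torsion-free nilpotent, and hence bi-orderable. Left-orderability does not in general pass from a subgroup of finite index to a torsion-free group containing it, so this does not by itself order $A$.

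\subsection{Main results}

We answer the question for the three classes defined above.

\begin{theorem}\label{main-1}
Every Artin group of spherical type, of FC type or of large type is left-orderable.
\end{theorem}

This includes the remaining spherical types $E_6$, $E_7$, $E_8$, $F_4$ and $H_4$. It follows that each of these groups acts faithfully on the real line, and that its group algebra over any field has no zero divisors and only trivial units (see \cite{DNR}). The proof goes through two reductions that hold for all Artin groups.

\begin{theorem}\label{main-2}
For every Artin group $A$, the following statements are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $A$ is left-orderable;
\item the pure subgroup $P$ is left-orderable;
\item $A_J$ is left-orderable for every $J\subseteq S$ in which all labels are finite.
\end{enumerate}
\end{theorem}

Thus $A$ is left-orderable whenever each $A_J$ in (c) is a direct product of groups of spherical type and of large type. We do not settle the question for all Artin groups. For example, the affine type $\tilde E_8$ and the triangle with labels $2,3,7$ are not covered.

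Our language of preorders and residue groups follows Nie's work on chainmail links \cite{Nie}; see also \cite{LNV}. There, left orders are replaced by left total preorders, which can be pulled back along arbitrary homomorphisms and therefore behave well under quotients and gluing. Non-orderability is then proved by forcing more and more elements into the residue group of an arbitrary preorder. We use residue groups for the opposite purpose. The intersection $K(A)$ of all residue groups is a group with no proper preorder of its own. So it is forced into the residue group of every preorder on every subgroup that contains it, and we can push it into smaller and smaller subgroups until it is trivial.

Dehn twists give the first preorder, and here their failure to be faithful does no harm. The preorder shows that the Burau representation at $q=-1$ is trivial on $K(A)$. We propagate this to every value of $q$, and the value $q=1$ gives $K(A)\subseteq P$. In spherical type, Marin's theorem then finishes the proof. In large type we also have to order $P$, which takes up the second half of the paper.

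Section~\ref{sec:2} introduces the common residue group, proves Theorem~\ref{main-2}, and reduces Theorem~\ref{main-1} to a statement about pure Artin groups of large type.

Section~\ref{sec:3} describes a $2$-complex for these groups, together with its meridians and walls.

Section~\ref{sec:4} uses the walls to show that the common residue group is trivial.

\section{Residue groups}\label{sec:2}

We use the following standard facts (see \cite{DNR}). Free groups and torsion-free abelian groups are left-orderable, and the class of left-orderable groups is closed under subgroups and extensions. By Conrad's criterion, a group is left-orderable if and only if, for all nontrivial $g_1,\ldots,g_k$, there are signs $\varepsilon_i$ such that no nonempty product of the $g_i^{\varepsilon_i}$ is trivial. A failure of this criterion is witnessed by finitely many relations. Hence a direct limit of left-orderable groups is left-orderable, even if the connecting maps are not injective.

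\begin{definition}
A left total preorder on a group $G$ is a total and transitive relation $\le$ preserved by left multiplication. Its residue group is the subgroup $\{g:1\le g\le 1\}$, which we allow to be all of $G$. The \emph{common residue group} $K(G)$ is the intersection of the residue groups of all left total preorders on $G$.
\end{definition}

\begin{lemma}\label{lem:K}
Let $G$ be a group.
\begin{enumerate}[label=(\alph*)]
\item Every homomorphism $G\to G'$ maps $K(G)$ into $K(G')$.
\item The subgroup $K(G)$ is characteristic and $G/K(G)$ is left-orderable. Thus $G$ is left-orderable if and only if $K(G)=1$.
\item We have $K(K(G))=K(G)$. Thus every homomorphism from $K(G)$ to a left-orderable group is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), pull back the preorders on $G'$. In particular $K(G)$ is characteristic. Well-order the left total preorders on $G$, and compare two elements by the first preorder that distinguishes them. This is a left total preorder with residue group $K(G)$, so it induces a left order on $G/K(G)$. This proves (b).

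The subgroup $K(K(G))$ is normal in $G$, and the quotient is an extension of the left-orderable groups $K(G)/K(K(G))$ and $G/K(G)$. By (a) and (b), the image of $K(G)$ in this quotient is trivial. This proves (c).
\end{proof}

The next lemma propagates a congruence from the first order to every order.

\begin{lemma}\label{lem:ring}
Let $\rho$ be a homomorphism from $G$ to the group of units of a ring. Let $I$ be a two-sided ideal such that the additive group $I^n/I^{n+1}$ is torsion-free for all $n\ge1$. If $\rho(K(G))\subseteq 1+I$, then $\rho(K(G))\subseteq 1+I^n$ for all $n\ge 1$.
\end{lemma}
\begin{proof}
If $\rho(K(G))\subseteq 1+I^n$, then $g\mapsto\rho(g)-1$ defines a homomorphism $K(G)\to I^n/I^{n+1}$. It is trivial by Lemma~\ref{lem:K}(c).
\end{proof}

We now compare an Artin group with its pure subgroup. The Dehn twist representation and the unfolding of labels in the proof are known constructions; see \cite{PV,Muh,Cri,CP}. We use Tits' theorems that the reflection representation of a Coxeter group is faithful, and that a word is reduced if and only if no sequence of braid moves produces two equal adjacent letters (see \cite{BB}). We write $\ell$ for word length in a Coxeter group.

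\begin{theorem}\label{thm:pure}
For every Artin group $A$, we have $K(A)=K(P)$.
\end{theorem}
\begin{proof}
It suffices to prove $K(A)\subseteq P$, since Lemma~\ref{lem:K} then gives
\[K(A)=K(K(A))\subseteq K(P)\subseteq K(A).\]

First, suppose that every label is $2$ or $3$. Join $s$ and $t$ by an edge when $m_{st}=3$, and orient the edges arbitrarily. On the free $\Z[q^{\pm1}]$-module with basis $e_s$ $(s\in S)$, define linear forms $f_s$ by
\[f_s(e_t)=\begin{cases}
1+q&\text{if }t=s,\\
-1&\text{if an edge goes from $s$ to $t$},\\
-q&\text{if an edge goes from $t$ to $s$},\\
0&\text{otherwise.}
\end{cases}\]
Put $E_s(x)=f_s(x)e_s$. The map $1-E_s$ has determinant $-q$, so it is invertible. If $m_{st}=2$, then $E_sE_t=E_tE_s=0$. If $m_{st}=3$, then $E_s^2=(1+q)E_s$ and $E_sE_tE_s=qE_s$ give
\[(1-E_s)(1-E_t)(1-E_s)=1-E_s-E_t+E_sE_t+E_tE_s,\]
which is symmetric in $s$ and $t$. Hence $\rho(\sigma_s)=1-E_s$ defines a representation of $A$, the Burau representation. At $q=1$ it is the reflection representation of $W$, so its kernel there is $P$.

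At $q=-1$, the matrix $(f_s(e_t))$ is skew-symmetric. Take an oriented annulus with oriented core $c_s$ for each $s$. For each edge, plumb the two corresponding annuli along a square, using disjoint squares for different edges. The two possible quarter turns give the two signs of intersection, so we can arrange that $c_s\cdot c_t=-f_s(e_t)|_{q=-1}$. Attach bands to make the result connected. We obtain a compact oriented surface $\Sigma$ with nonempty boundary. It deformation retracts to a graph containing the $c_s$ as edge-disjoint cycles, so their homology classes are linearly independent.

The curves $c_s$ and $c_t$ meet once if $m_{st}=3$ and are disjoint if $m_{st}=2$. Sending $\sigma_s$ to the Dehn twist about $c_s$ therefore defines a homomorphism from $A$ to the mapping class group of $\Sigma$ relative to its boundary. This mapping class group is left-orderable by \cite{RW,SW}, so $K(A)$ acts trivially on $H_1(\Sigma)$. With the appropriate common handedness, the twists act by $x\mapsto x+(c_s\cdot x)c_s$. On the span of the $c_s$, this action is $\rho$ at $q=-1$.

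Thus $\rho(g)\equiv1$ modulo $q+1$ for every $g\in K(A)$. By Lemma~\ref{lem:ring}, the congruence holds modulo every power of $q+1$, so $\rho(g)=1$. Setting $q=1$ gives $g\in P$.

Second, suppose that all labels are finite. Let $N$ be a positive common multiple of the numbers $m_{st}-1$, and take disjoint sets $V_s$ $(s\in S)$ of size $N$. When $m=m_{st}\ge3$, cover $V_s\cup V_t$ by disjoint paths with $m-1$ vertices each, alternating between $V_s$ and $V_t$. This is possible because one path starting in $V_s$ and one starting in $V_t$ together use $m-1$ vertices of each set. Let $A'$ and $W'$ be the Artin and Coxeter groups on $\bigcup_sV_s$, with label $3$ on the edges of these paths and label $2$ elsewhere. Let $\tau_s$ be the product of the commuting generators $\sigma_i$ $(i\in V_s)$.

For a path with $m-1$ vertices, let $x$ and $y$ be the products of the generators in the two color classes. The words $xyx\cdots$ and $yxy\cdots$ with $m$ factors are reduced words for the longest element of the symmetric group $S_m$, and they are equal in the braid group \cite{BS}. Hence $\sigma_s\mapsto\tau_s$ defines a homomorphism $A\to A'$, which induces $f\colon W\to W'$. Moreover, an alternating product of at most $m_{st}$ factors $\tau_s,\tau_t$ is a reduced word in $W'$.

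We claim that if $\ell(ws)>\ell(w)$, then $f(w)e_i$ is a positive root for every $i\in V_s$. We use induction on $\ell(w)$, the case $w=1$ being clear. Choose $t$ with $\ell(wt)<\ell(w)$. Write $w=vu$, where $u\in W_{\{s,t\}}$ and $v$ is the shortest element of $wW_{\{s,t\}}$. Then $\ell(v)<\ell(w)$ and $\ell(us)>\ell(u)$. By the previous paragraph, $f(u)e_i$ is a positive root supported on $V_s\cup V_t$. By the inductive hypothesis, $f(v)e_j$ is positive for all $j\in V_s\cup V_t$. The claim follows.

If $w\ne1$, choose $s$ with $\ell(ws)<\ell(w)$. Then $f(w)e_i=-f(ws)e_i$ is negative for $i\in V_s$, so $f$ is injective. The group $K(A)$ maps into $K(A')$, which has trivial image in $W'$ by the first case. Therefore $K(A)$ has trivial image in $W$.

Third, allow infinite labels, and let $w\ne1$ be an element of $W$. Replace every infinite label by an integer larger than $\ell(w)+1$. This defines quotients of $A$ and $W$. A reduced word for $w$ admits no new braid moves, so $w$ survives in the quotient of $W$. By the second case and Lemma~\ref{lem:K}(a), no element of $K(A)$ maps to $w$.
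\end{proof}

Passing to pure subgroups also gives a gluing theorem. We use the theorem of Godelle and Paris \cite{GP} that, for every $J\subseteq S$, there is a homomorphism $P\to P_J$ restricting to the identity on $P_J=P\cap A_J$.

\begin{theorem}\label{thm:glue}
Suppose that $m_{st}=\infty$. If $A_{S\setminus\{s\}}$ and $A_{S\setminus\{t\}}$ are left-orderable, then so is $A$.
\end{theorem}
\begin{proof}
Let $J$ be $S\setminus\{s\}$ or $S\setminus\{t\}$. By Theorem~\ref{thm:pure}, we have $K(A)\subseteq P$. The retraction $P\to P_J$ is trivial on $K(A)$ by Lemma~\ref{lem:K}(c), so $K(A)\cap A_J=1$. Since $K(A)$ is normal, it meets every conjugate of $A_J$ trivially. It therefore acts freely on the Bass--Serre tree of
\[A=A_{S\setminus\{s\}}*_{A_{S\setminus\{s,t\}}}A_{S\setminus\{t\}}.\]
So $K(A)$ is a free group, and Lemma~\ref{lem:K}(c) shows that it is trivial.
\end{proof}

Theorem~\ref{main-2} follows from Theorem~\ref{thm:pure}, and from Theorem~\ref{thm:glue} by induction on $|S|$. In spherical type, $P$ is bi-orderable by \cite{Mar}, so $A$ is left-orderable. The FC case then follows from Theorem~\ref{main-2}(c). By Theorem~\ref{main-2} again, the rest of Theorem~\ref{main-1} reduces to the following statement, which is proved in Section~\ref{sec:4}.

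\begin{theorem}\label{thm:large}
If $3\le m_{st}<\infty$ for all distinct $s,t\in S$, then $P$ is left-orderable.
\end{theorem}

\section{Salvetti complexes of large type}\label{sec:3}

From now on, assume that $3\le m_{st}<\infty$ for all $s\ne t$. Then $W_J$ is finite exactly when $|J|\le2$. We refer to \cite{BB,Dav} for the standard facts on Coxeter groups used below.

The Davis complex $D$ has vertex set $W$, an edge for each pair $\{w,ws\}$, and a $2m_{st}$-gon for each coset $wW_{\{s,t\}}$. With regular Euclidean polygons, it is a CAT(0) space. A \emph{wall} is the fixed set of a reflection. Each wall divides $W$ into two half-spaces, and each edge is crossed by exactly one wall. A polygon $R$ with $2m_R$ sides is crossed by $m_R$ walls, one for each pair of opposite sides. We denote this set of walls by $[R]$.

Two distinct walls cross at most one common polygon. Indeed, if they crossed $R$ and $R'$, both reflections would fix the geodesic between the centers of $R$ and $R'$. But their only common fixed point in $R$ is its center, so $R=R'$.

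The next lemma is where we need more than the dimension of $D$.

\begin{lemma}\label{lem:walls}
Let $R$ be a polygon and let $a\notin[R]$ be a wall. Then some wall in $[R]$ crosses no common polygon with $a$.
\end{lemma}
\begin{proof}
Call two walls \emph{transverse} if all four intersections of their half-spaces are nonempty. Distinct walls crossing a common polygon are transverse. We may assume that $R=W_{\{s,t\}}$. Suppose, for a contradiction, that $a\notin[R]$ is transverse to every wall in $[R]$.

Let $N_a$ be the half-space of $a$ that does not contain $1$. Only finitely many half-spaces $N_b$ contain $N_a$, so we may choose $a$ with $N_a$ maximal among the counterexamples. Suppose that $N_a\subsetneq N_b$ for a wall $b$. Then $b$ is not transverse to $a$, so $b\notin[R]$, and hence $R$ is disjoint from $N_b$. For each $c\in[R]$, both half-spaces of $c$ meet $R$ and meet $N_a\subseteq N_b$. Thus $c$ is transverse to $b$, contrary to maximality. So no such $b$ exists. In the terminology of Brink and Howlett \cite{BH}, the positive root $\alpha$ of $a$ dominates no other positive root.

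Let $B$ be the bilinear form with $B(e_u,e_u)=1$ and $B(e_u,e_v)=-\cos(\pi/m_{uv})\le-\frac12$ for $u\ne v$. The positive roots that dominate no other positive root form the smallest set that contains the simple roots and is closed under $\gamma\mapsto u\gamma$ whenever $-1<B(\gamma,e_u)<0$; see \cite{BH} or \cite[Section 4.7]{BB}. A positive root $\gamma$ whose support has two elements has both coefficients of the form $\sin(k\pi/m)/\sin(\pi/m)$ with $1\le k<m$. These are at least $1$, so
\begin{equation}\label{eq:root}
B(\gamma,e_u)\le-1\quad\text{for every $u$ outside the support of $\gamma$}.
\end{equation}
It follows that the support of $\alpha$ has at most two elements. It is not contained in $\{s,t\}$, because $a\notin[R]$.

If $\alpha$ is simple, then \eqref{eq:root} gives $B(\alpha,se_t)\le-1$. Otherwise, it gives $B(\alpha,e_s)\le-1$ or $B(\alpha,e_t)\le-1$. In either case, $B(\alpha,\beta)\le-1$ for the positive root $\beta$ of some $b\in[R]$. The cone spanned by $\alpha$ and $\beta$ then contains infinitely many roots, so no element of $W$ makes both negative. Hence $N_a\cap N_b=\emptyset$, which contradicts transversality.
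\end{proof}

A nonempty subset $U\subseteq W$ is \emph{convex} if it is an intersection of half-spaces. It then contains every shortest edge path between two of its points. Every finite subset of $W$ lies in a finite convex set, since only finitely many walls separate its points. Let $D_U$ be the union of the cells of $D$ with all vertices in $U$. For a wall $a$ crossing an edge of $D_U$, put $\Theta_a=a\cap D_U$. This is a graph, with a vertex for each edge of $D_U$ crossed by $a$ and an edge for each polygon of $D_U$ crossed by $a$.

\begin{lemma}\label{lem:convex}
If $U$ is finite and convex, then $D_U$ is contractible and every $\Theta_a$ is a tree.
\end{lemma}
\begin{proof}
Translate $U$ so that it contains $1$, and add its vertices in order of length. For $w\ne1$, the set $J=\{s:\ell(ws)<\ell(w)\}$ generates a finite group, so it has one or two elements. The cell $wW_J$ lies in $D_U$ by convexity, and the cells added with $w$ are exactly its faces containing $w$. So we attach either an edge along one endpoint or a polygon along an arc of its boundary. Neither changes the homotopy type, and $D_U$ is contractible.

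The wall $a$ divides $U$ into two convex sets $U^+$ and $U^-$. The two sides of $\Theta_a$ in $D_U$ deformation retract to the contractible complexes $D_{U^+}$ and $D_{U^-}$. By the Mayer--Vietoris sequence, the reduced homology of $\Theta_a$ vanishes.
\end{proof}

The Salvetti complex $X$ is the cover of the presentation $2$-complex of $A$ with fundamental group $P$. Its cells are as follows.
\begin{enumerate}[label=(\alph*)]
\item The vertex set is $W$.
\item Over each edge $\{w,ws\}$ of $D$, there are two directed edges $w\to ws$ and $ws\to w$.
\item Over each polygon $R$ of $D$, there is one $2$-cell $(w,R)$ for each vertex $w$ of $R$. It is bounded by the two directed paths of length $m_R$ from $w$ to the opposite vertex of $R$.
\end{enumerate}

Fix a finite convex set $U$, and let $X_U$ be the part of $X$ over $D_U$. Let $\cW$ be the set of walls crossing edges of $D_U$, and let $\cR$ be the set of polygons of $D_U$. Put
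\[d=|\cW|,\qquad r=\sum_{R\in\cR}(m_R-1).\]
A loop $w\to ws\to w$ is called a \emph{meridian} of the wall crossing $\{w,ws\}$.

\begin{lemma}\label{lem:homology}
All meridians in $X_U$ of a wall $a\in\cW$ have the same homology class $\mu_a$. These classes form a basis of $H_1(X_U;\Q)$, and $\chi(X_U)=1-d+r$. For $R\in\cR$ and $a\in[R]$, the classes $\mu_a$ and $\sum_{b\in[R]}\mu_b$ are represented by commuting elements of $\pi_1(X_U)$.
\end{lemma}
\begin{proof}
The part of $X$ over a polygon $R$ is a copy of the Salvetti complex of a group $A_{\{s,t\}}$. Conjugation by $\Delta=\sigma_s\sigma_t\cdots$, with $m_{st}$ letters, permutes $\sigma_s$ and $\sigma_t$. So meridians over opposite sides of $R$ are freely homotopic. Since $\Theta_a$ is connected, $\mu_a$ is well defined. Killing all meridians turns $\pi_1(X_U)$ into $\pi_1(D_U)=1$, so the $\mu_a$ span the first homology.

Fix a wall $a$ and a direction of crossing it. The two paths bounding a $2$-cell cross $a$ in this direction equally often. Hence the indicator function of the edges crossing $a$ in this direction is a cocycle. It takes the value $1$ on $\mu_a$ and $0$ on every other $\mu_b$, which proves linear independence.

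The central element $\Delta^2$ is a directed loop going once around $R$. By the same cocycles, its class is $\sum_{b\in[R]}\mu_b$. This gives the commuting representatives.

Finally, let $n$ be the number of edges of $D_U$. Lemma~\ref{lem:convex} gives $|U|-n+|\cR|=1$ and $n-\sum_Rm_R=d$. Therefore $\chi(X_U)=|U|-2n+2\sum_Rm_R=1-d+r$.
\end{proof}

Each wall $a\in\cW$, together with a direction of crossing it, determines a graph $Y\subseteq X_U$, which we call a \emph{track}. Its vertices are the midpoints of the edges crossing $a$ in the chosen direction. The boundary of a $2$-cell contains either none or two of these edges. In the latter case, the track has an edge joining the two midpoints across the cell.

\begin{lemma}\label{lem:track}
A track $Y$ of the wall $a$ is connected. The group $\pi_1(Y)$ has a free basis indexed by
\[\cW_a=\bigcup_{R\in\cR,\ a\in[R]}\bigl([R]\setminus\{a\}\bigr),\]
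in which the element indexed by $b$ has homology class $\mu_b$ in $X_U$.
\end{lemma}
\begin{proof}
Let $R\in\cR$ be crossed by $a$. Let $x_1,\ldots,x_m$, where $m=m_R$, be the consecutive vertices of $R$ on the side from which the chosen direction starts. The edges of $Y$ over $R$ lie in the cells $(x_i,R)$. So $Y$ is obtained from the tree $\Theta_a$ by replacing the edge corresponding to each $R$ with $m_R$ parallel edges. The loops formed by consecutive parallel edges give a free basis of $\pi_1(Y)$.

Slide the endpoints of the edge in $(x_i,R)$ to $x_1$ and $x_m$. It becomes homotopic to the path that goes from $x_1$ to $x_i$ against the directions of the edges, and then from $x_i$ to $x_m$ along them. The paths for $i$ and $i+1$ differ by a conjugate of the meridian $x_i\to x_{i+1}\to x_i$. The edges $\{x_i,x_{i+1}\}$ are crossed by the walls in $[R]\setminus\{a\}$, one each. The union defining $\cW_a$ is disjoint, because two walls cross at most one common polygon.
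\end{proof}

\section{Proof of Theorem~\ref{thm:large}}\label{sec:4}

The group $P$ is the direct limit of the groups $\pi_1(X_U)$ over the finite convex sets $U$ containing $1$. So it suffices to fix $U$ and to prove that $G=\pi_1(X_U)$ is left-orderable. We will show that no nontrivial loop in a track represents an element of $K(G)$.

Let $\fA$ be the graded associative $\Q$-algebra with generators $t_a$ $(a\in\cW)$ of degree one and relations
\[t_at_R=t_Rt_a\qquad(R\in\cR,\ a\in[R]),\qquad\text{where }t_R=\sum_{b\in[R]}t_b.\]
Call a subset of $\cW$ \emph{thin} if it contains no set $[R]$ with $R\in\cR$. Every $\cW_a$ is thin by Lemma~\ref{lem:walls}.

The induction in the next lemma is a form of the Koszul filtration argument of Conca, Trung and Valla \cite{CTV}. It is essential to treat all subsets of $\cW$ at once.

\begin{lemma}\label{lem:algebra}
The Hilbert series of $\fA$ is $h(z)=(1-dz+rz^2)^{-1}$. If $T$ is thin, then the elements $t_a$ $(a\in T)$ freely generate a free subalgebra of $\fA$.
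\end{lemma}
\begin{proof}
For $T\subseteq\cW$, let $L_T$ be the vector space with basis $x_a$ $(a\in T)$. For $R\in\cR$, put $x_R=\sum_{b\in[R]}x_b$, and let $M_R$ be the span of the tensors
\[y_{b,R}=x_b\otimes x_R-x_R\otimes x_b\qquad(b\in[R]).\]
These tensors sum to zero, and any $m_R-1$ of them form a basis of $M_R$. Consider the complex of left $\fA$-modules
\[C(T):\qquad \fA\otimes\bigoplus_{[R]\subseteq T}M_R\longrightarrow\fA\otimes L_T\longrightarrow\fA,\]
in homological degrees $2,1,0$, with differentials
\[u\otimes y_{b,R}\mapsto ut_b\otimes x_R-ut_R\otimes x_b,\qquad u\otimes x_a\mapsto ut_a.\]
Give $x_a$ internal degree $1$ and $y_{b,R}$ internal degree $2$. Write $H_i(T)_n$ for the homology in homological degree $i$ and internal degree $n$. The complex $C(\cW)$ is the beginning of the free resolution of $\Q$ associated with the presentation of $\fA$. Hence $H_0(\cW)=\Q$ and $H_1(\cW)=0$.

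For $a\in T$, let $T_a$ be the disjoint union of the sets $[R]\setminus\{a\}$ with $a\in[R]\subseteq T$. It is contained in $\cW_a$, so it is thin, and $C(T_a)$ has no term in homological degree $2$.

The quotient $C(T)/C(T\setminus\{a\})$ is free on $x_a$ in homological degree $1$. In homological degree $2$, it is free on the $y_{b,R}$ with $a\in[R]\subseteq T$ and $b\ne a$, one for each $b\in T_a$. Its differential is $y_{b,R}\mapsto t_b\otimes x_a$. So the quotient is $C(T_a)$ with both degrees shifted by one, and we obtain exact sequences
\begin{equation}\label{eq:exact}
H_2(T\setminus\{a\})_n\to H_2(T)_n\to H_1(T_a)_{n-1}\to H_1(T\setminus\{a\})_n\to H_1(T)_n.
\end{equation}

We prove by induction on $n$ that $H_1(T)_n=0$ for every $T\subseteq\cW$. This is clear for $n\le0$. If it holds for $n-1$, then the last map in \eqref{eq:exact} is injective for all $T$ and $a$. Adding the missing walls one at a time, we find that every $H_1(T)_n$ injects into $H_1(\cW)_n=0$.

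It follows that the first map in \eqref{eq:exact} is always surjective. Since $H_2(\emptyset)=0$, we get $H_2(\cW)=0$. Thus $C(\cW)$ is a resolution of $\Q$, and counting dimensions gives $(1-dz+rz^2)h(z)=1$.

If $T$ is thin, then $H_1(T)=0$ says that $\sum_{a\in T}u_at_a=0$ only if every $u_a\in\fA$ is zero. By induction on the degree, no nonzero homogeneous noncommutative polynomial in the $t_a$ $(a\in T)$ vanishes in $\fA$.
\end{proof}

Let $I$ be the augmentation ideal of $\Lambda=\Q G$, and put $\gr\Lambda=\bigoplus_{n\ge0}I^n/I^{n+1}$. This algebra is generated by $I/I^2=H_1(X_U;\Q)$. By Lemma~\ref{lem:homology}, the assignment $t_a\mapsto\mu_a$ defines a surjection $\fA\to\gr\Lambda$. The next lemma is of the kind proved by Labute \cite{Lab} and Anick \cite{Ani}. We include a proof based on the Golod--Shafarevich inequality.

\begin{lemma}\label{lem:graded}
The map $\fA\to\gr\Lambda$ is an isomorphism.
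\end{lemma}
\begin{proof}
Put $c_n=\dim\Lambda/I^{n+1}$ for $n\ge0$, and $c_n=0$ for $n<0$. Collapsing a maximal tree of $X_U$ gives a presentation of $G$ with $k$ generators and $l$ relators, where $k-l=d-r$ by Lemma~\ref{lem:homology}. The cellular chain complex of the universal cover gives an exact sequence $\Lambda^l\to\Lambda^k\to I\to0$. For $n\ge1$, tensoring with $\Lambda/I^n$ gives an exact sequence
\[(\Lambda/I^n)^l\longrightarrow(\Lambda/I^n)^k\longrightarrow I/I^{n+1}\longrightarrow0.\]
Modulo $I$, the matrix of the first map has rank $k-d$. The ring $\Lambda/I^n$ is local, so row and column operations split off an identity block of that size. What remains is an exact sequence
\[(\Lambda/I^n)^r\longrightarrow(\Lambda/I^n)^d\longrightarrow I/I^{n+1}\longrightarrow0\]
in which the first matrix has entries in $I/I^n$. The first map therefore factors through $(\Lambda/I^{n-1})^r$. Hence
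\[c_n-dc_{n-1}+rc_{n-2}\ge1,\]
and this also holds for $n=0$.

In other words, $(1-dz+rz^2)\sum_nc_nz^n\ge(1-z)^{-1}$ coefficientwise. By Lemma~\ref{lem:algebra}, the inverse $h(z)$ of $1-dz+rz^2$ has nonnegative coefficients. Multiplying by it gives
\[c_n\ge\dim\fA_0+\cdots+\dim\fA_n\]
for every $n$. So the surjection $\fA\to\gr\Lambda$ has no kernel.
\end{proof}

\begin{lemma}\label{lem:survive}
For every track $Y$, no nontrivial element of $\pi_1(Y)$ maps into $K(G)$.
\end{lemma}
\begin{proof}
Let $Y$ be a track of the wall $a$. Put $F=\pi_1(Y)$, and let $I_F$ be the augmentation ideal of $\Q F$. By Magnus' theorem on free groups (see \cite[Chapter 5]{MKS}), we have $\bigcap_nI_F^n=0$, and $\gr\Q F$ is the free algebra on the classes of $g-1$, where $g$ runs over a free basis of $F$.

Take the basis from Lemma~\ref{lem:track}. The map $\gr\Q F\to\gr\Lambda\cong\fA$ sends these classes to the $t_b$ with $b\in\cW_a$. Since $\cW_a$ is thin, this map is injective by Lemma~\ref{lem:algebra}.

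If $g\in F$ is nontrivial, then $g-1\in I_F^n\setminus I_F^{n+1}$ for some $n$. So the image of $g$ in $G$ does not lie in $1+I^{n+1}$. On the other hand, $G\subseteq1+I$, so $K(G)\subseteq1+I^{n+1}$ by Lemma~\ref{lem:ring}.
\end{proof}

Let $Z$ be the regular cover of $X_U$ with fundamental group $K(G)$. By Lemma~\ref{lem:survive}, the preimage of every track in $Z$ is a forest.

Let $Z_0$ be a finite connected subcomplex of $Z$ containing a $2$-cell. Choose a track whose preimage crosses this cell. The intersection of the preimage with $Z_0$ is a finite forest with at least one edge, so it has a vertex of degree one. This vertex is the midpoint of an edge $e$ of $Z_0$. Every occurrence of $e$ in the boundary of a $2$-cell of $Z_0$ contributes one to its degree. Hence $e$ is a free face, and we can collapse the unique $2$-cell containing it.

Repeating this step, we collapse $Z_0$ to a graph. So every finite connected subcomplex of $Z$ has free fundamental group. Thus $K(G)=\pi_1(Z)$ is a direct limit of free groups, and it is left-orderable. By Lemma~\ref{lem:K}(c), it is trivial. Hence $G$ is left-orderable, which proves Theorem~\ref{thm:large} and completes the proof of Theorem~\ref{main-1}.

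\begin{thebibliography}{BGMPP19}

\bibitem[Ani87]{Ani}
David Anick.
\newblock Inert sets and the Lie algebra associated to a group.
\newblock {\em Journal of Algebra}, 111:154--165, 1987.

\bibitem[AP19]{AP}
Diego Arcis and Luis Paris.
\newblock Ordering Garside groups.
\newblock {\em International Journal of Algebra and Computation}, 29:861--883, 2019.

\bibitem[BB05]{BB}
Anders Bj\"orner and Francesco Brenti.
\newblock {\em Combinatorics of Coxeter groups}.
\newblock Graduate Texts in Mathematics 231. Springer, 2005.

\bibitem[BG21]{Bla}
Rub\'en Blasco-Garc\'ia.
\newblock Poly-freeness of large even Artin groups.
\newblock {\em Journal of Group Theory}, 24, 2021.

\bibitem[BGMPP19]{BMP}
Rub\'en Blasco-Garc\'ia, Conchita Mart\'inez-P\'erez, and Luis Paris.
\newblock Poly-freeness of even Artin groups of FC type.
\newblock {\em Groups, Geometry, and Dynamics}, 13:309--325, 2019.

\bibitem[BH93]{BH}
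Brigitte Brink and Robert Howlett.
\newblock A finiteness property and an automatic structure for Coxeter groups.
\newblock {\em Mathematische Annalen}, 296:179--190, 1993.

\bibitem[BS72]{BS}
Egbert Brieskorn and Kyoji Saito.
\newblock Artin-Gruppen und Coxeter-Gruppen.
\newblock {\em Inventiones Mathematicae}, 17:245--271, 1972.

\bibitem[CP01]{CP}
John Crisp and Luis Paris.
\newblock The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group.
\newblock {\em Inventiones Mathematicae}, 145:19--36, 2001.

\bibitem[Cri99]{Cri}
John Crisp.
\newblock Injective maps between Artin groups.
\newblock In {\em Geometric group theory down under}, pages 119--137. de Gruyter, 1999.

\bibitem[CTV01]{CTV}
Aldo Conca, Ng\^o Vi\^et Trung, and Giuseppe Valla.
\newblock Koszul property for points in projective spaces.
\newblock {\em Mathematica Scandinavica}, 89:201--216, 2001.

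\bibitem[CW02]{CW}
Arjeh Cohen and David Wales.
\newblock Linearity of Artin groups of finite type.
\newblock {\em Israel Journal of Mathematics}, 131:101--123, 2002.

\bibitem[Dav08]{Dav}
Michael Davis.
\newblock {\em The geometry and topology of Coxeter groups}.
\newblock Princeton University Press, 2008.

\bibitem[Deh94]{Deh}
Patrick Dehornoy.
\newblock Braid groups and left distributive operations.
\newblock {\em Transactions of the American Mathematical Society}, 345:115--150, 1994.

\bibitem[Dig03]{Dig}
Fran\c{c}ois Digne.
\newblock On the linearity of Artin braid groups.
\newblock {\em Journal of Algebra}, 268:39--57, 2003.

\bibitem[DNR14]{DNR}
Bertrand Deroin, Andr\'es Navas, and Crist\'obal Rivas.
\newblock Groups, orders, and dynamics.
\newblock {\em arXiv preprint arXiv:1408.5805}, 2014.

\bibitem[DT92]{DT}
G\'erard Duchamp and Jean-Yves Thibon.
\newblock Simple orderings for free partially commutative groups.
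\newblock {\em International Journal of Algebra and Computation}, 2:351--355, 1992.

\bibitem[GP12]{GP}
Eddy Godelle and Luis Paris.
\newblock $K(\pi,1)$ and word problems for infinite type Artin--Tits groups, and applications to virtual braid groups.
\newblock {\em Mathematische Zeitschrift}, 272:1339--1364, 2012.

\bibitem[Lab85]{Lab}
John Labute.
\newblock The determination of the Lie algebra associated to the lower central series of a group.
\newblock {\em Transactions of the American Mathematical Society}, 288:51--57, 1985.

\bibitem[LNV23]{LNV}
Alexei Lisitsa, Zipei Nie, and Alexei Vernitski.
\newblock Automated reasoning for proving non-orderability of groups.
\newblock {\em arXiv preprint arXiv:2310.05891}, 2023.

\bibitem[Mar07]{Mar}
Ivan Marin.
\newblock Sur les repr\'esentations de Krammer g\'en\'eriques.
\newblock {\em Annales de l'Institut Fourier}, 57:1883--1925, 2007.

\bibitem[MKS66]{MKS}
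Wilhelm Magnus, Abraham Karrass, and Donald Solitar.
\newblock {\em Combinatorial group theory}.
\newblock Interscience, 1966.

\bibitem[MR06]{MR}
Jamie Mulholland and Dale Rolfsen.
\newblock Local indicability and commutator subgroups of Artin groups.
\newblock {\em arXiv preprint arXiv:math/0606116}, 2006.

\bibitem[M\"uh93]{Muh}
Bernhard M\"uhlherr.
\newblock Coxeter groups in Coxeter groups.
\newblock In {\em Finite geometry and combinatorics}, pages 277--287. Cambridge University Press, 1993.

\bibitem[Nie23]{Nie}
Zipei Nie.
\newblock Chainmail links and non-left-orderability.
\newblock {\em arXiv preprint}, October 2023.

\bibitem[PV96]{PV}
Bernard Perron and Jean-Pierre Vannier.
\newblock Groupe de monodromie g\'eom\'etrique des singularit\'es simples.
\newblock {\em Mathematische Annalen}, 306:231--245, 1996.

\bibitem[RW00]{RW}
Colin Rourke and Bert Wiest.
\newblock Order automatic mapping class groups.
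\newblock {\em Pacific Journal of Mathematics}, 194:209--227, 2000.

\bibitem[SW00]{SW}
Hamish Short and Bert Wiest.
\newblock Orderings of mapping class groups after Thurston.
\newblock {\em L'Enseignement Math\'ematique}, 46:279--312, 2000.

\bibitem[vdL83]{vdL}
Harm van der Lek.
\newblock {\em The homotopy type of complex hyperplane complements}.
\newblock PhD thesis, Nijmegen, 1983.

\bibitem[Waj99]{Waj}
Bronis{\l}aw Wajnryb.
\newblock Artin groups and geometric monodromy.
\newblock {\em Inventiones Mathematicae}, 138:563--571, 1999.

\end{thebibliography}
\end{document}
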